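\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\tr}{\operatorname{tr}}

\title[Property $\Gamma$ and $\sigma$-compact boundaries]{Uniform property $\Gamma$ and $\sigma$-compact tracial boundaries}
\author{Claude}
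\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that fibrewise property $\Gamma$ implies uniform property $\Gamma$ when the extremal traces form a countable union of compact spaces with Haver's property C. On the other hand, every Polish space which is not $\sigma$-compact is the tracial boundary of a separable unital nuclear C$^*$-algebra for which the implication fails. So are the Hilbert cube and a certain weakly infinite dimensional compactum. In particular, there are non-trivial separable W$^*$-bundles of hyperfinite II$_1$ factors, and there is a weakly infinite dimensional compactum without property C.
\end{abstract}
\maketitle

\section{Introduction}

Many theorems about stably finite C$^*$-algebras are proved by establishing an approximation property in each tracial von Neumann algebra completion and then making it uniform over the traces. A basic test case is property $\Gamma$, which goes back to Murray and von Neumann (\cite{MvN}). This paper asks how far the topology of the extremal traces alone allows it to be made uniform.

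Let $A$ be a C$^*$-algebra whose set $T(A)$ of tracial states is non-empty and compact, and let $\tau\in\partial_eT(A)$. By Dixmier's work (\cite{Di}), the factor $\pi_\tau(A)''$ has property $\Gamma$ exactly when, for each finite $\F\subseteq A$ and $\eps>0$, some self-adjoint contraction $u\in A$ satisfies
\begin{equation}\label{eq:gamma}
\|[u,y]\|_{2,\tau}<\eps,\quad |\tau(uy)|<\eps,\quad\text{and}\quad \tau(u^2)>1-\eps\qquad (y\in\F).
\end{equation}
We say that $A$ has \emph{fibrewise property $\Gamma$} if this holds for every extremal $\tau$. It has \emph{uniform property $\Gamma$} (\cite{CETWW}) if one $u$ works for all traces at once.

Evington and Schafhauser proved that the two conditions agree when $\partial_eT(A)$ is compact and finite dimensional (\cite{ES}), extending the nuclear case from \cite{KR,Sa,TWW}. For simple nuclear algebras, Zhang (\cite{Zh}) and Lin (\cite{Lin1,Lin2}) obtained $\mathcal Z$-stability theorems for certain non-compact boundaries. In particular, \cite{Lin2} treats $\sigma$-compact countable dimensional boundaries, assuming strict comparison and stable rank one. Recent work derives uniform property $\Gamma$ for nuclear algebras from stable rank, dimension growth or comparison hypotheses (\cite{Va,KT,OAI,EHSSTW}), and Toms has shown that it is not automatic, even for simple AH algebras (\cite{To}).

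Our first theorem weakens both topological hypotheses of \cite[Theorem~1.1]{ES} and makes no further assumption on the algebra. Property C, recalled in Section~\ref{sec:C}, holds for finite dimensional compact Hausdorff spaces, for countable dimensional compact metrisable spaces, and for some compacta which are not countable dimensional.

\begin{theorem}\label{thm:main}
Let $A$ be a $C^*$-algebra with $T(A)$ non-empty and compact. Suppose $\partial_eT(A)$ is a countable union of compact sets with property {\rm C}. Then uniform and fibrewise property $\Gamma$ are equivalent for $A$.
\end{theorem}

One might hope to drop $\sigma$-compactness, at least in finite dimensions, or to relax property C to weak infinite dimensionality. Neither is possible. We write $\mathcal R$ for the hyperfinite II$_1$ factor.

\begin{theorem}\label{thm:counter}
There is a weakly infinite dimensional compact metrisable space $K$ for which the following holds. Let $P$ be a Polish space which either is not $\sigma$-compact or contains a copy of $K$. Then there is a separable unital nuclear $C^*$-algebra $A$ without uniform property $\Gamma$ such that $\partial_eT(A)\cong P$ and $\pi_\tau(A)''\cong\mathcal R$ for all $\tau\in\partial_eT(A)$.
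\end{theorem}

For example, $P$ can be the zero dimensional space of irrational numbers, the Hilbert cube, or $K$ itself. The tracial boundary of a separable unital C$^*$-algebra is always Polish, so in finite dimensions the two theorems give a complete answer.

\begin{corollary}\label{cor:exact}
Let $P$ be a non-empty Polish space which is finite dimensional or, more generally, has property {\rm C}. The following are equivalent:
\begin{enumerate}[\rm(i)]
\item $P$ is $\sigma$-compact;
\item every unital $C^*$-algebra with tracial boundary homeomorphic to $P$ and fibrewise property $\Gamma$ has uniform property $\Gamma$;
\item statement {\rm(ii)} holds for separable nuclear $C^*$-algebras.
\end{enumerate}
\end{corollary}

There is also a version for Ozawa's W$^*$-bundles. Its second part gives a negative answer to the triviality problem for separable bundles with fibre $\mathcal R$, which arose from \cite{Oz} (see also \cite[Section~3]{BBSTWW}). Mommaerts recently used spectral gap methods to construct a bundle with fixed factorial fibre which is not locally trivial (\cite{Mo}).

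\begin{theorem}\label{thm:bundles}
\begin{enumerate}[\rm(i)]
\item A $W^*$-bundle of {\rm II}$_1$ factors over a compact Hausdorff space with property {\rm C} has property $\Gamma$ if and only if all of its fibres do.
\item Over $K$, and over the Hilbert cube, there is a $\|\cdot\|_{2,\rm u}$-separable $W^*$-bundle with all fibres isomorphic to $\mathcal R$ which does not have property $\Gamma$, and so is not trivial.
\end{enumerate}
\end{theorem}

The space $K$ cannot have property C. Whether every weakly infinite dimensional compactum has property C is an old question in dimension theory (see \cite{AG,Fe}). A counterexample was announced by Borst, but we know of no published proof. The construction in Section~\ref{sec:wid} uses no operator algebras.

The proof in \cite{ES} rests on a bound for the number of colours in an open cover. We have no such bound, and instead add up local solutions of \eqref{eq:gamma} with square-root weights. A central limit theorem shows that the sum is almost Gaussian however many terms occur, so its sign is again a solution. Two convexity arguments then pass from compact sets of extremal traces to all traces.

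The counterexamples come from an Euler class, as do those of Dixmier and Douady (\cite{DD}), Hirshberg, R{\o}rdam and Winter (\cite{HRW}), and Toms (\cite{To}). Our basic algebra is a noncommutative relative of Dranishnikov's fibration over a product of real projective spaces (\cite{Dr}). Property C is known to rule out that commutative phenomenon (see \cite{GV}). The additional work here lies in controlling the tracial boundary.

Section~\ref{sec:prelim} contains preliminaries, and Section~\ref{sec:positive} proves the positive results. The space $K$ is built in Section~\ref{sec:wid} and the algebras in Section~\ref{sec:algebras}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Traces}
A trace means a tracial state, and $\|a\|_{2,\tau}=\tau(a^*a)^{1/2}$. For unital $A$, the set $T(A)$, if non-empty, is a Choquet simplex (\cite[Theorem~3.1.18]{Sak}). We refer to \cite{Al} for Choquet theory. We need the following form of the central decomposition, with no separability assumption.

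\begin{lemma}[{cf.\ \cite[Lemma~10]{Oz}}]\label{lem:central}
Let $A$ be unital, let $L\subseteq\partial_eT(A)$ be compact, and let $\mu$ be a Radon probability measure on $L$ with barycentre $\tau_\mu$. Put $N_\mu=\pi_{\tau_\mu}(A)''$. Then $\pi_{\tau_\mu}$ extends to a $^*$-homomorphism $\Theta\colon C(L,A)\to N_\mu$ with the following property. For each normal positive tracial functional $\sigma$ on $N_\mu$, there is $f\in L^1(\mu)_+$ with integral $\sigma(1)$ such that
\begin{equation}\label{eq:central}
\sigma(\Theta(c))=\int_Lf(\tau)\,\tau(c(\tau))\,d\mu(\tau),\qquad c\in C(L,A).
\end{equation}
For $\sigma=\tau_\mu$ we have $f=1$.
\end{lemma}

\begin{proof}
The measure $\mu$ is maximal, as is every positive measure below it. Since $T(A)$ is a simplex, integration is an additive bijection from maximal positive measures to positive tracial functionals. It therefore maps the order interval $[0,\mu]$ onto $[0,\tau_\mu]$. The Radon--Nikodym theorems for measures and for traces now give a unital linear order isomorphism $\theta\colon L^\infty(\mu)\to Z(N_\mu)$ with
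\[
\tau_\mu\big(\theta(f)\pi_{\tau_\mu}(a)\big)=\int_Lf(\tau)\tau(a)\,d\mu(\tau).
\]
A unital order isomorphism of commutative C$^*$-algebras is multiplicative, so we may set $\Theta(f\otimes a)=\theta(f)\pi_{\tau_\mu}(a)$. Each $\sigma$ has a density with respect to $\tau_\mu$ lying in $L^1(Z(N_\mu))_+$, and this gives \eqref{eq:central}.
\end{proof}

\subsection{Property \texorpdfstring{$\Gamma$}{Gamma}}\label{sec:gamma}
The next definition lets us handle C$^*$-algebras and W$^*$-bundles together.

\begin{definition}
Let $A$ be a unital C$^*$-algebra, $\G\subseteq A$ a norm compact set, and $\eta>0$. A self-adjoint contraction $a\in A$ is \emph{$(\G,\eta)$-balanced at} $\tau\in T(A)$ if
\[
\max_{y\in\G}\|[a,y]\|_{2,\tau}<\eta\quad\text{and}\quad\max_{y\in\G}|\tau(ay)|<\eta.
\]
For a non-empty closed face $X\subseteq T(A)$, the pair $(A,X)$ has \emph{property $\Gamma$} if, for all finite $\F\subseteq A$ and $\eps>0$, there is $u\in A$ which is $(\F,\eps)$-balanced at $\tau$ and satisfies $\tau(1-u^2)<\eps$ for every $\tau\in X$.
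\end{definition}

Being balanced is an open condition on $\tau$. For $X=T(A)$, the definition is uniform property $\Gamma$ for the two approximate projections $(1\pm u)/2$. This is equivalent to the version with any number of projections; see \cite[Proposition~2.3]{CETW} and \cite[Section~2.4]{ES}.

If $A$ is non-unital and $T(A)$ is compact, then $T(A)$ is a closed face of the traces on the unitisation $\tilde A$. By Dini's theorem, an approximate unit of $A$ converges to $1$ in $\|\cdot\|_{2,\tau}$ uniformly over this face. So $A$ has uniform property $\Gamma$ exactly when $(\tilde A,T(A))$ has property $\Gamma$.

If $\M$ is a W$^*$-bundle with factorial fibres, the probability measures on its base give a closed face $X\subseteq T(\M)$ whose extreme boundary is the base. Property $\Gamma$ for $\M$ is property $\Gamma$ for $(\M,X)$; see \cite[Propositions~3.6 and~3.14]{TC} and \cite[Section~2]{ES}.

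\begin{lemma}\label{lem:fibre}
Let $A$ be unital and suppose $\pi_\tau(A)''$ is a {\rm II}$_1$ factor with property $\Gamma$. For all compact $\G\subseteq A$ and $\eta>0$, there is $a\in A$ which is $(\G,\eta)$-balanced at $\tau$ and satisfies $\tau(1-a^2)<\eta$.
\end{lemma}

\begin{proof}
By \cite{Di}, the factor has an asymptotically central net of self-adjoint unitaries of trace zero. Every weak$^*$ cluster point is central with trace zero, so the net tends weak$^*$ to $0$. Now use Kaplansky's density theorem.
\end{proof}

\subsection{Property C}\label{sec:C}
A space has \emph{property} C (\cite{Hav,AG}) if, for every sequence $(\mathcal U_n)$ of open covers, there are families $\mathcal V_n$ of pairwise disjoint open sets such that each member of $\mathcal V_n$ lies in a member of $\mathcal U_n$ and $\bigcup_n\mathcal V_n$ covers the space. In a compact space, finitely many sets suffice.

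Property C passes to closed subspaces. It also passes to the union of two compact subsets of a Hausdorff space: use the odd covers for one and the even covers for the other, shrink the resulting finite families to closed sets, and swell these to disjoint open sets. Finite dimensional compact Hausdorff spaces and countable dimensional separable metrisable spaces have property C. So does Pol's compactum (\cite{Pol}), which is not countable dimensional. See \cite[Section~6.3]{En} and \cite{Fe}.

A \emph{partition} between disjoint closed sets $E$ and $E'$ is a closed set whose complement is the disjoint union of an open set containing $E$ and an open set containing $E'$. A compact metrisable space is \emph{weakly infinite dimensional} if every sequence of pairs of disjoint closed sets admits partitions with empty intersection. Property C implies this condition.

\section{Property C and property \texorpdfstring{$\Gamma$}{Gamma}}\label{sec:positive}

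This section proves Theorem~\ref{thm:main} in four steps. The first is an estimate at a single trace, which is used in both the second and the fourth.

\begin{notation}
Given a finite set $\F$ in a unital C$^*$-algebra, $R\in\N$, and a compact set $S$ of self-adjoint elements, put
\[
\G(S)=S\cup\{ye^{iks}:y\in\F,\ s\in S,\ k\in\mathbb Z,\ |k|\leq R\}.
\]
This set is compact, and it contains $\F$ when $S$ is non-empty.
\end{notation}

\subsection{The central limit argument}
We follow the classical telescoping proof of the central limit theorem for martingales. What matters is that $\delta$ does not depend on the number $N$ of summands.

\begin{lemma}\label{lem:clt}
For $\eps>0$, there are $\delta\in(0,1)$, $R\in\N$ and a continuous function $\chi\colon\R\to[-1,1]$ with the following property. Let $\tau$ be a trace on a unital $C^*$-algebra and $\F$ a finite set of contractions containing $1$. Let $a_1,\dots,a_N$ be self-adjoint contractions, let $t_1,\dots,t_N\in[0,\delta]$ have sum $1$, and put $s_n=\sum_{m\leq n}t_m^{1/2}a_m$, with $s_0=0$. Suppose that
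\begin{enumerate}[\rm(i)]
\item each $a_n$ is $(\G(\{s_{n-1}\}),2^{-n}\delta)$-balanced at $\tau$, and
\item $\sum_nt_n\tau(1-a_n^2)\leq\delta$.
\end{enumerate}
Then $\chi(s_N)$ is $(\F,\eps)$-balanced at $\tau$ and $\tau(1-\chi(s_N)^2)<\eps$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the standard Gaussian measure. A suitable Fej\'er mean of $\operatorname{sgn}(\sin x)$ is an odd real trigonometric polynomial $\chi$ with $|\chi|\leq1$ and $\int(1-\chi^2)\,d\gamma<\eps/2$. Let $R$ be twice its degree. All implied constants below depend only on $\chi$.

For self-adjoint $s,a$ and arbitrary $y$, we have
\begin{equation}\label{eq:exp}
\|[e^{is},y]\|_{2,\tau}\leq\|[s,y]\|_{2,\tau},\qquad
\|e^{i(s+a)}-e^{is}e^{ia}\|_{2,\tau}\leq\|[s,a]\|_{2,\tau}.
\end{equation}
These follow by differentiating $e^{irs}ye^{-irs}$ and $e^{-ir(s+a)}e^{irs}e^{ira}$ in $r$.

Fix $y\in\F$ and an integer $k$ with $|k|\leq R$, and put $\phi_n=\tau(ye^{iks_n})$. By (i) and \eqref{eq:exp},
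\[
\phi_n=\tau\big(ye^{iks_{n-1}}e^{ikt_n^{1/2}a_n}\big)+O(2^{-n}\delta).
\]
Taylor's theorem gives, in operator norm,
\[
e^{ikt_n^{1/2}a_n}=e^{-k^2t_n/2}+ikt_n^{1/2}a_n+\tfrac12k^2t_n(1-a_n^2)+O(t_n^{3/2}).
\]
The second term contributes $O(2^{-n}\delta)$ to $\phi_n$ by (i). The third contributes $O(t_n\tau(1-a_n^2))$, since $1-a_n^2\geq0$. Hence
\[
\phi_n-e^{-k^2t_n/2}\phi_{n-1}=O\big(2^{-n}\delta+t_n\tau(1-a_n^2)+t_n\delta^{1/2}\big).
\]
Iterating and using (ii), we get $\phi_N=e^{-k^2/2}\tau(y)+O(\delta^{1/2})$. As $e^{-k^2/2}=\int e^{ikx}\,d\gamma(x)$, it follows that
\[
\tau(yq(s_N))=\tau(y)\int q\,d\gamma+O(\delta^{1/2})\qquad\text{for }q=\chi\text{ and }q=1-\chi^2.
\]
The two integrals are $0$ and less than $\eps/2$, respectively. Finally, $\|[s_N,y]\|_{2,\tau}\leq\delta$ by (i), so $\|[\chi(s_N),y]\|_{2,\tau}=O(\delta)$ by \eqref{eq:exp}. Any sufficiently small $\delta$ will do.
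\end{proof}

\subsection{The partition of unity argument}
We now choose successive generations of local solutions, each balanced with respect to all earlier generations. Property C allows us to use at most one element of each generation at any given trace.

\begin{lemma}\label{lem:pou}
Let $A$ be unital and let $L\subseteq\partial_eT(A)$ be a non-empty compact set with property {\rm C} such that $\pi_\tau(A)''$ has property $\Gamma$ for all $\tau\in L$. For finite $\F\subseteq A$ and $\eps>0$, there is $b\in C(L,A)$ such that $b(\tau)$ is $(\F,\eps)$-balanced at $\tau$ and $\tau(1-b(\tau)^2)<\eps$ for all $\tau\in L$.
\end{lemma}

\begin{proof}
We may assume that $\F$ consists of contractions and contains $1$. Take $\delta,R,\chi$ from Lemma~\ref{lem:clt}. We recursively choose finite open covers $\mathcal U_n$ of $L$ and self-adjoint contractions $a_{n,U}$ for $U\in\mathcal U_n$. At stage $n$, consider the compact set
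\[
S_n=\Big\{\sum_{m<n}\sum_{U\in\mathcal U_m}c_{m,U}a_{m,U}:c_{m,U}\in[0,1]\Big\}.
\]
By Lemma~\ref{lem:fibre} and compactness of $L$, we can arrange that $a_{n,U}$ is $(\G(S_n),2^{-n}\delta)$-balanced at $\tau$ and $\tau(1-a_{n,U}^2)<\delta$ for all $\tau\in U$.

Fix an integer $M\geq1/\delta$. For each residue class modulo $M$, apply property C to the covers $\mathcal U_n$ with $n$ in that class, and take a partition of unity subordinate to the resulting finite cover. Divide all of these functions by $M$. We obtain finite disjoint families $\mathcal V_1,\dots,\mathcal V_N$ and continuous functions $h_{n,V}\colon L\to[0,\delta]$, for $V\in\mathcal V_n$, with total sum $1$. Here $h_{n,V}$ vanishes off $V$, and $V$ lies in some $U(n,V)\in\mathcal U_n$. Set
\[
b(\tau)=\chi\Big(\sum_{n=1}^N\sum_{V\in\mathcal V_n}h_{n,V}(\tau)^{1/2}a_{n,U(n,V)}\Big).
\]
Given $\tau$ and $n$, at most one $V\in\mathcal V_n$ contains $\tau$. Put $t_n=h_{n,V}(\tau)$ and $a_n=a_{n,U(n,V)}$ if there is one, and $t_n=0$, $a_n=0$ otherwise. Lemma~\ref{lem:clt} applies to these data and gives the result.
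\end{proof}

\subsection{Control at the remaining traces}
The functions $h_{n,V}$ need not come from central elements of $A$, and $b$ says nothing about traces outside $L$. Both problems can be solved because being balanced is a convex condition.

\begin{lemma}\label{lem:global}
Let $A$ and $L$ be as in Lemma~\ref{lem:pou}. For compact $\G\subseteq A$ and $\eta>0$, there is $a\in A$ which is $(\G,\eta)$-balanced at every trace on $A$ and satisfies $\tau(1-a^2)<\eta$ for all $\tau\in L$.
\end{lemma}

\begin{proof}
Put $\eps=\eta/3$, let $\F$ be a finite $\eps$-dense subset of $\G$, and take $b$ from Lemma~\ref{lem:pou}. It is enough to find a self-adjoint contraction $a\in A$ for which the functions
\begin{align}
\tau&\mapsto\|a-b(\tau)\|_{2,\tau}^2-\eps^2&&\text{on }L,\label{eq:c1}\\
\sigma&\mapsto\|[a,y]\|_{2,\sigma}^2-\eps^2&&\text{on }T(A),\label{eq:c2}\\
\sigma&\mapsto\operatorname{Re}(\lambda\sigma(ay))-\eps&&\text{on }T(A)\label{eq:c3}
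\end{align}
are strictly negative for all $y\in\F$ and $\lambda\in\{\pm1,\pm i\}$. Together they define a continuous function $\psi_a$ on the disjoint union $\Omega$ of $L$ and finitely many copies of $T(A)$. The map $a\mapsto\psi_a$ is pointwise convex.

Suppose no $\psi_a$ is strictly negative. The functions in $C(\Omega,\R)$ which strictly dominate some $\psi_a$ form an open convex set which omits $0$ and is stable under adding positive functions. The Hahn--Banach theorem gives a Radon probability measure $\nu$ with $\int\psi_a\,d\nu\geq0$ for all $a$.

Let $\mu$ be a probability measure on $L$ of which $\nu|_L$ is a multiple, and take $\Theta$ from Lemma~\ref{lem:central}. The functions \eqref{eq:c2} and \eqref{eq:c3} are affine in $\sigma$. So $\int\psi_a\,d\nu$ is a fixed convex combination of
\begin{equation}\label{eq:c4}
\|\pi_{\tau_\mu}(a)-\Theta(b)\|_{2,\tau_\mu}^2-\eps^2
\end{equation}
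and of values of \eqref{eq:c2} and \eqref{eq:c3} at fixed traces $\sigma_1,\dots,\sigma_r$.

Let $\rho$ be the average of $\tau_\mu,\sigma_1,\dots,\sigma_r$. These traces all extend normally to $N=\pi_\rho(A)''$, and $N_\mu$ is a direct summand of $N$. Consider the self-adjoint contraction $x=\Theta(b)\oplus0\in N$. Applying \eqref{eq:central} to $\sigma_j|_{N_\mu}$ gives
\begin{align*}
\|[x,\pi_\rho(y)]\|_{2,\sigma_j}&\leq\max_{\tau\in L}\|[b(\tau),y]\|_{2,\tau}<\eps,\\
|\sigma_j(x\pi_\rho(y))|&\leq\max_{\tau\in L}|\tau(b(\tau)y)|<\eps.
\end{align*}
Thus every term of the convex combination, including \eqref{eq:c4}, is negative when $x$ is substituted for $\pi_\rho(a)$. By Kaplansky's density theorem, $\int\psi_a\,d\nu<0$ for some self-adjoint contraction $a\in A$. This is a contradiction.
\end{proof}

\subsection{The exhaustion argument}
A second use of Lemma~\ref{lem:clt}, now with constant weights, combines countably many compact sets.

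\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:bundles}(i)]
The uniform condition clearly implies the fibrewise one. For the converse, Section~\ref{sec:gamma} reduces us to a unital algebra $A$ and a closed face $X\subseteq T(A)$, where $\partial_eX=\bigcup_nL_n$, each $L_n$ is compact with property C, and $\pi_\tau(A)''$ has property $\Gamma$ for $\tau\in\partial_eX$. We may assume that the $L_n$ are non-empty and increasing.

Fix $\eps>0$ and a finite set $\F$ of contractions containing $1$, and take $\delta,R,\chi$ from Lemma~\ref{lem:clt}. Having chosen $a_1,\dots,a_{n-1}$, let
\[
S_n=\Big\{\sum_{m<n}c_ma_m:c_m\in[0,1]\Big\}.
\]
Lemma~\ref{lem:global} gives $a_n$ which is $(\G(S_n),2^{-n}\delta)$-balanced at every trace and for which $g_n(\tau)=\tau(1-a_n^2)$ is less than $2^{-n}$ on $L_n$.

The continuous affine functions $g_n\colon X\to[0,1]$ tend to zero pointwise on $\partial_eX$. By the Choquet--Bishop--de Leeuw theorem and dominated convergence, they do so on $X$, and hence weakly in $C(X)$. By Mazur's theorem, every tail of $(g_n)$ has a finite convex combination bounded by $\delta$. Average at least $1/\delta$ such combinations with disjoint sets of indices. This gives $t_1,\dots,t_N\in[0,\delta]$ with sum $1$ and $\sum_nt_ng_n\leq\delta$ on $X$.

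Lemma~\ref{lem:clt} now applies at every $\tau\in X$, so $u=\chi(\sum_nt_n^{1/2}a_n)$ witnesses property $\Gamma$ for $(A,X)$.
\end{proof}

\section{A weakly infinite dimensional space}\label{sec:wid}

In this section, spaces are compact and metrisable, and $H^*$ is \v Cech cohomology with coefficients in $\mathbb F_2$. Put
\[
d_i=2^{3^i},\qquad n_j=d_1+\dots+d_j,\qquad K_0=\prod_{i=1}^\infty\R P^{d_i}.
\]
Then $H^*(K_0)=\mathbb F_2[x_1,x_2,\dots]/(x_i^{d_i+1}:i\geq1)$, where $x_i$ is the first Stiefel--Whitney class of the $i$th tautological line bundle. The classes we need are the top Dickson polynomials
\begin{equation}\label{eq:dickson}
\Delta_m=\prod_{\emptyset\neq S\subseteq\{1,\dots,m\}}\ \sum_{i\in S}x_i.
\end{equation}

\begin{proposition}\label{prop:wid}
There are a weakly infinite dimensional compact metrisable space $K$ and a continuous map $K\to K_0$ under which every $\Delta_m$ pulls back to a non-zero class.
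\end{proposition}

We obtain $K$ by infinitely many blow-ups, each of which supplies partitions for one finite family of pairs. Families with the same first member are treated on different level sets of one function. This bounds the total effect on cohomology.

\subsection{The construction}
For a continuous map $g\colon Z\to\R^{n+1}$, let
\[
Z[g]=\{(z,u)\in Z\times S^n:g(z)=|g(z)|u\}.
\]
The projection $Z[g]\to Z$ is onto, and it is a homeomorphism if $g$ has no zeros.

To each integer $T\geq1$, assign a tuple $(j,c_1,\dots,c_{n_j})$ of positive integers which are at most $T$. Do this so that every tuple of this shape is assigned at least once. We call $j$ the \emph{label} of step $T$, and we put $t_T=1/(T+1)$. Recursively choose $f_T\in C(K_{T-1},\R)$ and define
\begin{equation}\label{eq:tower}
K_T=K_{T-1}[g_T],\qquad g_T=(f_j-t_T,f_{c_1},\dots,f_{c_{n_j}}),
\end{equation}
where functions on earlier spaces are pulled back. Let $K=\varprojlim K_T$.

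We choose the $f_T$ to be dense in $C(K,\R)$. To do so, reserve in advance disjoint infinite sets of indices $I_a\subseteq\{a+1,a+2,\dots\}$ for $a\geq0$. Once $K_a$ is built, let $(f_T)_{T\in I_a}$ be a dense sequence in $C(K_a,\R)$.

\begin{lemma}\label{lem:wid}
The space $K$ is weakly infinite dimensional.
\end{lemma}

\begin{proof}
Let $(E_i,E_i')_{i\geq0}$ be pairs of disjoint closed sets. Choose $c_i$ with $f_{c_i}\leq-1$ on $E_i$ and $f_{c_i}\geq1$ on $E_i'$. Put $j=c_0$ and take $T$ with tuple $(j,c_1,\dots,c_{n_j})$. The sphere coordinate of $K_T$ gives a map $(u_0,\dots,u_{n_j})\colon K\to S^{n_j}$ with $u_i<0$ on $E_i$ and $u_i>0$ on $E_i'$. The sets $u_i^{-1}(0)$ are partitions with empty intersection.
\end{proof}

\subsection{The Mayer--Vietoris argument}
A \emph{module} will mean a graded module over the mod $2$ Steenrod algebra. Call a module \emph{$j$-small} if
\begin{equation}\label{eq:small}
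\Sq^k\xi=0\quad\text{whenever $\xi$ is homogeneous, $k\geq0$ and $k\geq\deg\xi-n_j$.}
\end{equation}
For a word $w=j_1\cdots j_r$ in the positive integers, say that $M$ has \emph{type $w$} if there are submodules $M=M_0\supseteq\dots\supseteq M_r=0$ such that each $M_{l-1}/M_l$ is $j_l$-small.

Having type $w$ is preserved by submodules, quotients, finite direct sums and the suspension $\Sigma$. Letters may be inserted into $w$, by repeating terms of the filtration. If $M'\to M\to M''$ is exact and $M'$, $M''$ have types $w'$, $w''$, then $M$ has type $w''w'$.

For a map $p\colon Z'\to Z$, write $H^*(p)$ for the cohomology of the mapping cylinder relative to $Z'$. For closed $Y\subseteq Z$, write $p_Y$ for the restriction $p^{-1}(Y)\to Y$. If $q\colon Z''\to Z'$ is another map and $Z=Y\cup Y'$ with $Y,Y'$ closed, there are exact sequences of modules
\begin{gather}
H^*(p)\to H^*(Z)\to H^*(Z'),\label{eq:pair}\\
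H^*(p)\to H^*(pq)\to H^*(q),\label{eq:triple}\\
\Sigma H^*(p_{Y\cap Y'})\to H^*(p)\to H^*(p_Y)\oplus H^*(p_{Y'}).\label{eq:mv}
\end{gather}

\begin{lemma}\label{lem:one}
For $g\colon Z\to\R^{n_j+1}$, the module $H^*(Z[g]\to Z)$ is $j$-small.
\end{lemma}

\begin{proof}
Define $\hat Z\supseteq Z[g]$ by the same equation as $Z[g]$, with $u$ ranging over the closed unit ball. The fibres of $\hat Z\to Z$ are points or balls, so this map induces an isomorphism on cohomology by the Vietoris--Begle theorem. The set $\hat Z\setminus Z[g]$ is the product of $g^{-1}(0)$ with an open ball. By excision,
\[
H^*(Z[g]\to Z)\cong H^*(\hat Z,Z[g])\cong\Sigma^{n_j+1}H^*(g^{-1}(0)).
\]
Steenrod squares commute with suspension, and $\Sq^k$ vanishes on cohomology classes of degree less than $k$. This gives \eqref{eq:small}.
\end{proof}

\begin{lemma}\label{lem:type}
For every $b\geq1$, the module $H^*(K_b\to K_0)$ has type $w$ for a word $w$ in which each letter $j$ occurs at most $3^{j-1}$ times.
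\end{lemma}

\begin{proof}
Let $w_{b+1}$ be the empty word, and put $w_j=w_{j+1}\,j\,w_{j+1}w_{j+1}$ for $1\leq j\leq b$. We will show that $w=w_1$ works.

Let $0\leq a\leq a'\leq b$, let $Z\subseteq K_a$ be closed, and write $Z_T$ for its preimage in $K_T$. Call a step $T\in(a,a']$ \emph{active over $Z$} if $g_T$ has a zero in $Z_{T-1}$. For other steps, $Z_T\to Z_{T-1}$ is a homeomorphism. We prove the following for all $a,a',Z$, by downward induction on $j$:
\begin{quote}
if all active steps have label at least $j$, then $H^*(Z_{a'}\to Z)$ has type $w_j$.
\end{quote}

The label of step $T$ is at most $T$, so steps $T<j$ are not active. This settles the case $a'<j$, and in particular the case $j=b+1$. Otherwise it allows us to assume $a\geq j-1$, so that $f_j$ is defined on $Z$. Write $p$ for the map $Z_{a'}\to Z$.

Divide an interval containing $f_j(Z)$ into finitely many consecutive closed intervals. Arrange that each contains at most one of $t_1,\dots,t_b$ and that none of these numbers is an endpoint. For one such interval $I$, put $W=Z\cap f_j^{-1}(I)$. By \eqref{eq:tower}, a step $T$ with label $j$ can be active over $W$ only if $t_T\in I$. So there is at most one such step. If there is one, factor $p_W$ as
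\[
W_{a'}\to W_T\to W_{T-1}\to W.
\]
The induction hypothesis applies to the outer maps, and Lemma~\ref{lem:one} applies to the middle one. By \eqref{eq:triple}, $H^*(p_W)$ has type $w_{j+1}\,j\,w_{j+1}$. If there is no such step, the same conclusion follows directly from the induction hypothesis.

Let $Y$ and $Y'$ be the unions of the sets $W$ over the even and the odd intervals, respectively. Both are finite disjoint unions of closed sets, so $H^*(p_Y)\oplus H^*(p_{Y'})$ has type $w_{j+1}\,j\,w_{j+1}$. No step with label $j$ is active over $Y\cap Y'$, so $H^*(p_{Y\cap Y'})$ has type $w_{j+1}$. By \eqref{eq:mv}, $H^*(p)$ has type $w_j$.
\end{proof}

\subsection{Survival of the Dickson classes}
The bound in Lemma~\ref{lem:type} depends neither on $b$ nor on the $d_i$. We chose the $d_i$ large enough to absorb it.

\begin{proof}[Proof of Proposition~\ref{prop:wid}]
Order monomials lexicographically by their exponent sequences $(e_1,e_2,\dots)$. Let $\xi\in\mathbb F_2[x_1,x_2,\dots]$ be non-zero and homogeneous, with least exponent sequence $(e_i)$. Fix $j$ and put $k=\sum_{i>j}e_i$. We claim that $\Sq^k\xi$ is non-zero, with least exponent sequence
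\begin{equation}\label{eq:double}
(e_1,\dots,e_j,2e_{j+1},2e_{j+2},\dots).
\end{equation}
Indeed, the terms of $\xi$ whose first $j$ exponents are $e_1,\dots,e_j$ sum to $x_1^{e_1}\cdots x_j^{e_j}\zeta$, where $\zeta$ has degree $k$ in the later variables. Steenrod squares never lower an exponent. So no term of $\Sq^k\xi$ has a smaller initial segment of length $j$, and the terms with the same initial segment sum to
\[
x_1^{e_1}\cdots x_j^{e_j}\Sq^k\zeta=x_1^{e_1}\cdots x_j^{e_j}\zeta^2.
\]
This proves the claim. Note that if $e_i\leq d_i$ for all $i$, then $k\geq\deg\xi-n_j$.

By Lemma~\ref{lem:wid}, it remains to show that $\Delta_m\neq0$ in $H^*(K)$. Otherwise, by continuity of \v Cech cohomology, $\Delta_m$ lies in the kernel $M$ of $H^*(K_0)\to H^*(K_b)$ for some $b$. By \eqref{eq:pair}, $M$ has the type $w=j_1\cdots j_r$ of Lemma~\ref{lem:type}. Let $(M_l)$ be a corresponding filtration.

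Define polynomials $\xi_0=\Delta_m,\xi_1,\dots,\xi_r$ by applying the operation above with $j=j_1,\dots,j_r$ in turn. The least monomial of the factor indexed by $S$ in \eqref{eq:dickson} is $x_{\max S}$, so that of $\Delta_m$ is $\prod_{i\leq m}x_i^{2^{i-1}}$. By \eqref{eq:double}, the exponent of $x_i$ in the least monomial is doubled only at letters $j<i$. It therefore never exceeds
\[
2^{i-1}\cdot2^{\sum_{j<i}3^{j-1}}\leq d_i.
\]
It follows inductively from \eqref{eq:small} that the class of $\xi_l$ lies in $M_l$. Thus $\xi_r=0$ in $H^*(K_0)$. But $\xi_r$ contains a monomial in which each $x_i$ has exponent at most $d_i$, a contradiction.
\end{proof}

\begin{remark}
One can see directly that $K$ fails property C. Otherwise, applying the definition to trivialising covers would give an open cover $V_1,\dots,V_m$ of $K$ with the $i$th line bundle trivial over $V_i$. The sum of the first $m$ line bundles would then have a nowhere zero section, so $x_1\cdots x_m=0$ in $H^*(K)$. This monomial divides $\Delta_m$.
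\end{remark}

\section{Boundaries for which property \texorpdfstring{$\Gamma$}{Gamma} can fail}\label{sec:algebras}

We first build an algebra with boundary $K$, then a subalgebra with zero dimensional boundary, and finally enlarge these boundaries to prescribed Polish spaces.

We use the following standard fact. Let $D$ be unital and let $C(K)\subseteq A\subseteq C(K,D)$ be a C$^*$-subalgebra, with fibres $A(z)=\{a(z):a\in A\}$. Then the extremal traces of $A$ are exactly the extremal traces of the fibres, composed with evaluation. Indeed, an extremal trace restricts to a point evaluation on the central subalgebra $C(K)$, and $C_0(K\setminus\{z\})$ generates the kernel of evaluation at $z$.

\subsection{The Euler class obstruction}
Put $V_i=\R^{d_i+1}$. The map $K\to K_0$ assigns to each $z\in K$ a line $\ell_i(z)\subseteq V_i$, with orthogonal projection $p_i(z)$. Let $D_n$ be the complex Clifford algebra of $V_{2n-1}\oplus V_{2n}$. It is generated by self-adjoint elements $c(v)$, real linear in $v$, with $c(v)^2=|v|^2$. It is a full matrix algebra, as the dimension is even. Let $D=\bigotimes_nD_n$, the ungraded tensor product, with trace $\tr$.

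Let $B\subseteq C(K,D)$ be generated by $C(K)$ and the functions
\[
c_{i,v}(z)=c(p_i(z)v),\qquad i\geq1,\ v\in V_i.
\]
It is an inductive limit of subhomogeneous algebras, and so is nuclear. Given $z$, choose unit vectors $v_i\in\ell_i(z)$. Each pair $c(v_{2n-1}),c(v_{2n})$ consists of anticommuting self-adjoint unitaries, and different pairs commute. Hence $B(z)\cong M_{2^\infty}$, and $z\mapsto\tr\circ\operatorname{ev}_z$ is a homeomorphism of $K$ onto $\partial_eT(B)$.

\begin{lemma}\label{lem:scalar}
Every self-adjoint $b\in B$ takes a scalar value at some point of $K$. Consequently, no unital $C^*$-algebra with a unital $^*$-homomorphism to $B$ has uniform property $\Gamma$.
\end{lemma}

\begin{proof}
By density and compactness of $K$, we may assume that $b$ lies in the algebra generated by $C(K)$ and the $c_{i,v}$ with $i\leq m$. The ordered products $\prod_{i\in S}c(v_i)$, for $S\subseteq\{1,\dots,m\}$, are orthonormal with respect to $\tr$. Each becomes self-adjoint after multiplication by $1$ or $\sqrt{-1}$, depending only on $S$. As $z$ varies, the real line it then spans forms a bundle isomorphic to $\bigotimes_{i\in S}\ell_i$.

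Thus $z\mapsto b(z)-\tr(b(z))1$ is a section of the real vector bundle
\[
\bigoplus_{\emptyset\neq S\subseteq\{1,\dots,m\}}\ \bigotimes_{i\in S}\ell_i.
\]
Its top Stiefel--Whitney class is $\Delta_m$, which is non-zero by Proposition~\ref{prop:wid}. So the section has a zero.

If $A$ maps unitally to $B$ and $u\in A$ is self-adjoint, it follows that $\tau(u^2)=\tau(u)^2$ for some $\tau\in T(A)$. Then $|\tau(u)|<1/2$ and $\tau(1-u^2)<1/2$ cannot both hold.
\end{proof}

\subsection{Disconnecting the boundary}
Lemma~\ref{lem:scalar} applies to every unital subalgebra of $B$. Removing a generator over a closed subset of $K$ makes the extremal traces over that subset form a clopen set.

\begin{lemma}\label{lem:zero}
There is a nuclear unital $C^*$-subalgebra $B_0\subseteq B$ such that $\partial_eT(B_0)$ is zero dimensional and every extremal trace factors through a quotient isomorphic to $M_{2^\infty}$.
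\end{lemma}

\begin{proof}
Choose $h_n\in C(K,\R)$ such that the sets $\{h_n\neq0\}$ form a base for $K$. Let $B_0$ be generated by $C(K)$, the $c_{i,v}$ with $4\nmid i$, and the products $h_nc_{4n,v}$. Like $B$, it is a limit of subhomogeneous algebras.

In the fibre at $z$, the tensor factor $M_2$ generated by $c(v_{4n-1})$ and $c(v_{4n})$ is replaced by ${\rm C}^*(c(v_{4n-1}))\cong\C^2$ whenever $h_n(z)=0$. The other factors are unchanged. So
\[
B_0(z)\cong C\big(\{\pm1\}^{\{n:h_n(z)=0\}}\big)\otimes M_{2^\infty}.
\]
An extremal trace $\tau$ is therefore a product trace on the fibre at some point $z(\tau)$, and it factors through $M_{2^\infty}$.

Define $\xi_n(\tau)\in V_{4n-1}$ by $\langle\xi_n(\tau),v\rangle=\tau(c_{4n-1,v})$. This is a unit vector in $\ell_{4n-1}(z(\tau))$ if $h_n(z(\tau))=0$, and it is zero otherwise. The maps $z$ and $\xi_n$ are continuous on $\partial_eT(B_0)$.

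These maps also determine the topology. Indeed, $c_{i,v}c_{i,v'}\in C(K)$, so a word in the generators of $B_0$ reduces to an element of $C(K)$ times a product containing at most one generator for each index $i$. The trace of this product is a product of terms $\langle\xi_n(\tau),v\rangle$ if all its indices have the form $4n-1$, and it is zero otherwise.

It remains to show that $z$ and the $\xi_n$ are continuous for the topology generated by the clopen subsets of $\partial_eT(B_0)$. The set $z^{-1}(\{h_n\neq0\})=\{\xi_n=0\}$ is clopen, since $|\xi_n|\in\{0,1\}$. This deals with $z$, and with $\xi_n$ at its zeros. Any other point has a clopen neighbourhood on which $\xi_n=\pm v\circ z$, for a continuous local unit section $v$ of $\ell_{4n-1}$. The sign is continuous, so it is constant on a smaller clopen neighbourhood. This completes the proof.
\end{proof}

\subsection{Enlarging the boundary}
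Haydon showed that every Polish space is the extreme boundary of a simplex (\cite{Hay}). We need a relative version, in which a quotient algebra is prescribed. We add finitely many extreme points at a time, as in the representing matrices of Lazar and Lindenstrauss (\cite{LL}).

\begin{lemma}\label{lem:enlarge}
Let $A_0$ be a separable unital nuclear $C^*$-algebra, each of whose extremal traces factors through a quotient isomorphic to $M_{2^\infty}$. Suppose $P_0=\partial_eT(A_0)$ is a non-empty closed subspace of a Polish space $P$. Then $A_0$ is a quotient of a separable unital nuclear $C^*$-algebra $A$ with $\partial_eT(A)\cong P$ and $\pi_\tau(A)''\cong\mathcal R$ for all $\tau\in\partial_eT(A)$.
\end{lemma}

\begin{proof}
Put $X_0=T(A_0)$ and $U=P\setminus P_0$. We may assume $U\neq\emptyset$.

\emph{Step 1: a compactification.} Fix a compatible metric on $X_0$. By Hausdorff's extension theorem (\cite{Hau}), its restriction to $P_0$ extends to a compatible metric on $P$. Glue $X_0$ and $P$ along $P_0$ by setting $d(x,p)=\inf_{q\in P_0}(d(x,q)+d(q,p))$. The result is a separable metric space. Let $Z$ be a metrisable compactification of it, and use a metric of $Z$ from now on.

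The set $U$ is dense in $Z\setminus X_0$. Being Polish, it is a $G_\delta$ in $Z$. Write $Z\setminus U=\bigcup_{n\geq0}F_n$ for closed sets $X_0=F_0\subseteq F_1\subseteq\cdots$. Each $Z\setminus F_n$ is locally compact and $\sigma$-compact. It therefore has a countable cover by non-empty compact sets with a point finite family of open neighbourhoods in $Z\setminus F_n$. We can take the diameters of these neighbourhoods to be less than $2^{-n}$, with only finitely many above any positive bound.

Enumerating all of these covers together gives compact sets $C_k$ and open sets $O_k$, for $k\geq0$, with $C_k\subseteq O_k\subseteq Z\setminus X_0$ and $\operatorname{diam}O_k\to0$, such that
\begin{enumerate}[(a)]
\item each point of $Z\setminus X_0$ lies in some $C_k$;
\item each point of $U$ lies in infinitely many $C_k$;
\item each point of $Z\setminus U$ lies in only finitely many $O_k$.
\end{enumerate}

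\emph{Step 2: the inductive system.} Let $\mathcal Q$ be the universal UHF algebra. We construct finite sets $\emptyset=S_0\subseteq S_1\subseteq\cdots\subseteq U$ and put $A_k=A_0\oplus\mathcal Q^{S_k}$. Then $X_k=T(A_k)$ is the convex hull of $X_0$ and vertices $e_s$, $s\in S_k$, and it is a face of $X_{k+1}$. We also construct continuous maps $r_k\colon Z\to X_k$ which fix $X_0$ pointwise and satisfy
\begin{equation}\label{eq:vertex}
r_k^{-1}(e_s)=\{s\},\qquad s\in S_k.
\end{equation}
Dugundji's extension theorem gives a retraction $r_0\colon Z\to X_0$.

Given $S_k$ and $r_k$, take a small $\delta>0$. Cover $C_k$ by finitely many open subsets of $O_k$ of diameter less than $\delta$. Each non-empty one either contains two points of $U$ or consists of a single point of $U$. So there is a finite set $T\subseteq U\cap O_k$, containing $S_k\cap O_k$, such that every point of $C_k\setminus T$ is at distance less than $\delta$ from two points of $T$. The open sets
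\[
Z\setminus(C_k\cup T)\quad\text{and}\quad\big(O_k\cap\operatorname{Ball}(s,\delta)\big)\setminus(T\setminus\{s\}),\quad s\in T,
\]
cover $Z$. Let $g$ and $(g_s)_{s\in T}$ form a partition of unity with exactly these cozero sets. Then $g_s^{-1}(1)=\{s\}$. Put $S_{k+1}=S_k\cup T$ and
\begin{equation}\label{eq:r}
r_{k+1}(z)=g(z)r_k(z)+\sum_{s\in T}g_s(z)e_s.
\end{equation}
This map agrees with $r_k$ off $O_k$. It satisfies \eqref{eq:vertex}, because the $e_s$ are extreme.

Every rational convex combination of extremal traces on $A_k$ is induced by a unital $^*$-homomorphism to $\mathcal Q$. So for $s\in T\setminus S_k$ we can choose a unital $^*$-homomorphism $\phi_s\colon A_k\to\mathcal Q$ inducing a trace as close to $r_k(s)$ as we wish. Embed $A_k$ in $A_{k+1}$ by $a\mapsto(a,(\phi_s(a))_s)$. The induced map $q_k\colon X_{k+1}\to X_k$ fixes $X_k$, and
\[
q_kr_{k+1}(z)-r_k(z)=\sum_{s\in T}g_s(z)\big(q_k(e_s)-r_k(z)\big).
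\]
By choosing first $\delta$ and then the $\phi_s$, we can put this difference in any given convex weak$^*$ neighbourhood of zero, for all $z$ at once.

For $\sigma\in X_j$, let $m_j(\sigma)$ be the measure on $Z$ which gives each $s\in S_j$ the coefficient of $e_s$ in $\sigma$. We make the above differences so small that, for each $j$, the maps $q_j\cdots q_{k-1}r_k$ converge uniformly as $k\to\infty$ to a map $r^{(j)}\colon Z\to X_j$ with
\begin{equation}\label{eq:close}
\|m_j(r^{(j)}(z))-m_j(r_j(z))\|\leq2^{-j},\qquad z\in Z.
\end{equation}
This imposes only finitely many conditions at each stage.

Let $A=\varinjlim A_k$. It is separable, unital and nuclear. It has no finite dimensional representations, as it contains $A_0$ unitally. So its extremal traces generate $\mathcal R$ by Connes' theorem (\cite{Co}). The coordinate projections make each $A_k$ a quotient of $A$. In this way the $X_k$ become faces of $T(A)=\varprojlim X_k$, with dense union.

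The $r^{(j)}$ define a continuous map $r\colon Z\to T(A)$. If $(r_k(z))_k$ is eventually constant, then $r(z)$ is its eventual value. Thus $r$ fixes $X_0$, we have $r(s)=e_s$ for $s\in\bigcup_kS_k$, and $r(Z\setminus U)\subseteq\bigcup_kX_k$ by (c). In particular, $T(A)$ is the closed convex hull of $r(Z)$.

\emph{Step 3: the extreme boundary.} The weak$^*$ limit $\gamma_z=\lim_km_k(r_k(z))$ exists for every $z\in Z$. For $z\in X_0$ it is zero. For $z\in U$ it is the point mass $\delta_z$, by (b), \eqref{eq:r} and $\operatorname{diam}O_k\to0$. For any other $z$, it is a probability measure which is not a point mass, by (a), (c) and \eqref{eq:vertex}.

Let $p\in P$, and let $\nu$ be a probability measure on $Z$ with $r(p)=\int r\,d\nu$. Restrict these traces to $A_j$, apply the affine map $m_j$, and let $j\to\infty$. By \eqref{eq:close} and dominated convergence,
\[
\gamma_p=\int_Z\gamma_z\,d\nu(z).
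\]
If $p\in U$, then $\gamma_z=\delta_p$ for $\nu$-almost every $z$, so $\nu=\delta_p$. If $p\in P_0$, then $\nu$ is carried by $X_0$, and again $\nu=\delta_p$ because $p$ is extreme in $X_0$.

Every trace on $A$ has the form $\int r\,d\nu$. It follows that $r(p)$ is extremal and that $r^{-1}(r(p))=\{p\}$. As $Z$ is compact, $r$ restricts to a homeomorphism of $P$ onto $r(P)\subseteq\partial_eT(A)$.

Conversely, by Milman's theorem, every extremal trace is $r(z)$ for some $z\in Z$. If $z\notin U$, then $r(z)$ is an extreme point of some $X_k$, and so lies in $P_0\cup r(S_k)$. Hence $r(P)=\partial_eT(A)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Take $K$ from Proposition~\ref{prop:wid}. If $P$ contains a copy of $K$, apply Lemma~\ref{lem:enlarge} with $A_0=B$.

If $P$ is not $\sigma$-compact, it contains a closed copy of $\N^\N$ by Hurewicz's theorem (\cite[Theorem~7.10]{Ke}). Every zero dimensional Polish space embeds in $\N^\N$ as a closed set (\cite[Theorem~7.8]{Ke}). So Lemma~\ref{lem:enlarge} applies with $A_0=B_0$ from Lemma~\ref{lem:zero}.

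In both cases the resulting algebra maps unitally to $B$, so it fails uniform property $\Gamma$ by Lemma~\ref{lem:scalar}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exact} and Theorem~\ref{thm:bundles}(ii)]
In the corollary, compact subsets of $P$ have property C, so (i)$\Rightarrow$(ii) follows from Theorem~\ref{thm:main}. The implication (ii)$\Rightarrow$(iii) is trivial, and (iii)$\Rightarrow$(i) follows from Theorem~\ref{thm:counter}.

For the bundles, apply Theorem~\ref{thm:counter} with $P$ equal to $K$ or to the Hilbert cube, which contains every compact metrisable space. By \cite[Theorem~3]{Oz}, the uniform tracial completion of the resulting algebra is a $\|\cdot\|_{2,\rm u}$-separable W$^*$-bundle over $P$ with fibres $\mathcal R$. It fails property $\Gamma$ by \cite[Proposition~5.20]{TC}. The trivial bundle has property $\Gamma$, as constant sections show.
\end{proof}

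\begin{remark}
We have not decided whether property C is necessary, that is, whether every compact metrisable space without it is the boundary of some algebra with fibrewise but not uniform property $\Gamma$. The Polish spaces left undecided by Theorems~\ref{thm:main} and~\ref{thm:counter} are the $\sigma$-compact ones which contain a compact set without property C but contain no copy of $K$.
\end{remark}

\end{document}
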